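\documentclass[12pt]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cW{\mathcal{W}}
\def\cX{\mathcal{X}}
\def\sP{\mathsf{P}}
\def\sQ{\mathsf{Q}}
\def\sR{\mathsf{R}}
\newcommand{\Ainf}{A_{\rm inf}}
\newcommand{\BdR}{B_{\rm dR}^+}
\newcommand{\Dst}{D_{\rm st}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\hotimes}{\mathbin{\widehat\otimes}}

\newtheorem{theo}{Theorem}
\newtheorem*{cor}{Corollary}
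\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}

\begin{document}

\title{On an arithmetic Barannikov--Kontsevich inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a regular scheme, proper and flat over the ring of integers of a $p$-adic field $K$. In each degree $i$, we bound the Artin conductor of $H^i(X_{\bar K},\QQ_p)$ by the length of one hypercohomology group of a derived exterior power of the cotangent complex of $X$ (by the mean of $p$ such lengths if $K$ is absolutely unramified). These powers play the role of the complex $(\Omega^\bullet,df\wedge)$, and Bloch's conductor formula only concerns their Euler characteristic. There is no assumption on the special fibre, on the dimension or on $p$.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection{}
Let $f$ be a holomorphic function on a complex manifold $\cX$, projective near $f^{-1}(0)$. Sabbah \cite{Sab} proved the following local form of a theorem of Barannikov and Kontsevich: for all $i$,
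\[
\dim H^{i}\bigl(f^{-1}(0),\phi_f\CC\bigr)=\dim H^{i+1}\bigl(f^{-1}(0),(\Omega_\cX^\bullet,df\wedge)\bigr).
\]
Ogus and Vologodsky \cite{OV} later proved the theorem of Barannikov and Kontsevich by reduction modulo $p$, and Mochizuki \cite{Moc} extended it to functions with compact critical set on K\"ahler manifolds.

The left-hand side is at least the codimension of the monodromy invariants in the $i$-th cohomology group of a nearby fibre, that is, the Artin conductor of this group. So coherent cohomology bounds the conductor \emph{in each degree}. Our aim is to prove such a bound when $f$ is replaced by the structure morphism of a regular scheme over a $p$-adic ring, where the conductor also measures wild ramification.

\subsection{}\label{numnot}
Let $K$ be a complete discretely valued field of characteristic $0$, with perfect residue field $\kappa$ of characteristic $p>0$. Denote by $O$ its ring of integers, by $e$ its absolute ramification index and by $G_K$ its absolute Galois group. Let $X$ be a regular scheme, proper and flat over $O$, of pure relative dimension $n$. For $r>n$, put
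\[
\cK_r=\bigl(L\Lambda^rL_{X/O}\bigr)[-r],\qquad h_r^j=\len_OH^j(X,\cK_r),
\]
where $L_{X/O}$ is the cotangent complex. The complex $\cK_r$ is supported where $X$ is not smooth, so the $h^j_r$ are finite. If $X$ is the zero scheme of a function $f$ on a smooth $O$-scheme $P$, then $\cK_r=(\Omega_{P/O}^\bullet|_X,df\wedge)$ for all $r>n$. A regular $X$ has this form locally, but we do not assume that it has it globally.

The conductor formula conjectured by Bloch \cite{Bl} can be written
\[
\sum_i(-1)^ih_r^{i+1}=\chi(X_{\bar K})-\chi(X_{\bar\kappa})+\sum_i(-1)^i\Sw H^i(X_{\bar K},\QQ_\ell)
\]
(see \cite{KS,FM}). It is due to Bloch for curves, and to Kato and Saito \cite{KS} when the reduced special fibre has normal crossings. See Beraldo and Pippi \cite{BP1,BP2} for isolated singularities and for the general case. Being an alternating sum, the formula does not in general bound the conductor of a given cohomology group.

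\subsection{}
A de Rham representation $V$ of $G_K$ is potentially semistable \cite{Be}, so the inertia group $I_K$ and a nilpotent operator $N$ act on $D_{\rm pst}(V)$. The Artin conductor of $V$ is \cite{Fo}
\[
\Art(V)=\Sw D_{\rm pst}(V)+\dim V-\dim(\ker N)^{I_K}.
\]

\begin{theo}\label{thmmain}
Let $X$ be as in \S\ref{numnot}. For all $i$ and all $r>n$ one has
\[
\Art H^i_\et(X_{\bar K},\QQ_p)\leq
\begin{cases}
h_r^{i+1}&\text{if }e>1,\\[4pt]
\dfrac1p\bigl(h_r^{i+1}+h_{r+1}^{i+1}+\dots+h_{r+p-1}^{i+1}\bigr)&\text{if }e=1.
\end{cases}
\]
\end{theo}

\subsection{Remark}
For $n=0$ this is an equality, namely the conductor--discriminant formula. In every dimension there are wildly ramified examples with equality in all degrees, but equality does not hold in general (\S\ref{numex}). The theorem concerns the $p$-adic conductor. It is expected to agree with the $\ell$-adic one \cite{Fo}, and we do not address this question.

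\subsection{}
A de Rham representation is crystalline if and only if its conductor vanishes. Hence:

\begin{cor}
If $H^{i+1}(X,\cK_r)=0$ for $n<r\leq n+p$, then $H^i_\et(X_{\bar K},\QQ_p)$ is crystalline.
\end{cor}

\subsection{}
Let now $X$ be regular, proper and flat over $\ZZ$, of pure relative dimension $n$, and define $\cK_r$ using $L_{X/\ZZ}$. Let $\mathfrak f_i$ be the conductor of $H^i$, its exponent at $p$ being $\Art H^i_\et(X_{\bar\QQ_p},\QQ_p)$. Applying theorem \ref{thmmain} at each prime gives:

\begin{cor}
Let $m$ be the product of the primes over which $X$ is not smooth. Then $\mathfrak f_i^{\,m}$ divides the order of the finite group $\bigoplus_{r=n+1}^{n+m}H^{i+1}(X,\cK_r)$.
\end{cor}

\subsection{}\label{numlat}
The conductor will enter the proof as the rate of decay of a sequence of lattices. Put $W=W(\kappa)$ and $K_0=W[1/p]$. Let $v_K$ be the normalized valuation of $K$, and $d_K$ the valuation of the different of $K/K_0$. Let $C$ be the completion of $\bar K$, let $\Ainf\subset\BdR$ be Fontaine's rings, and let $\xi$ generate the kernel of $\Ainf\to O_C$.

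Let $V$ be a representation of $G_K$ of dimension $b$ such that $D=(V\otimes\BdR)^{G_K}$ has dimension $b$ over $K$. Let $T\subset V$ be a stable lattice, and put
\[
\Lambda_a=D\cap\bigl(T\otimes\Ainf+V\otimes\xi^a\BdR\bigr).
\]
Fix $a_0$ such that $D$ injects into $V\otimes\BdR/\xi^{a_0}$. For $a\geq a_0$, the $W$-module $\Lambda_a$ spans $D$ and contains no $K_0$-line, so it is a lattice.

\begin{theo}\label{thmlat}
One has
\[
\liminf_{a\to\infty}\ \frac1a\len_W(\Lambda_{a_0}/\Lambda_a)\ \geq\ \Art(V)+b\,d_K.
\]
\end{theo}

The idea of reading the conductor from radii of convergence in $\BdR$ is due to Colmez \cite{Co}, who attaches such a radius to each vector of $D$. Theorem \ref{thmlat} is a version of his result for volumes. It needs estimates which are uniform in the vector, so we prove it directly.

\subsection{}
In the proof of theorem \ref{thmmain}, the direct image $f_+\cO$ used in \cite{Sab} is replaced by the prismatic cohomology of Bhatt and Scholze \cite{BS}. The role of $\partial_t$ is played by the Sen operator \cite{BL,AHLB}. Since $X$ is regular, this operator is invertible in high degrees of the conjugate filtration. This is a form of the $F$-smoothness of regular rings discovered by Bhatt and Mathew \cite{BM}.

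One obtains in this way an upper bound for the decay of the lattices $\Lambda_a$. Compared with theorem \ref{thmlat}, it gives theorem \ref{thmmain} only up to an error $eb/(p-1)$, which comes from the valuation of $a!$. (Similar factorials occur, for Euler characteristics, in Morin's work \cite{Mor}.) The main point is to remove this error. To do so we impose integrality conditions along the Frobenius translates $\varphi^k(\xi)=0$ as well. The $k$-th translate gains $eb/p^k$, and these gains add up exactly to $eb/(p-1)$.

\section{Proof of theorem \protect\ref{thmmain}}

Theorem \ref{thmlat} is proved independently in \S\ref{seclat}, and we use it freely. Base change to $O\otimes_WW(\bar\kappa)$ preserves regularity, lengths and conductors, so we assume that $\kappa$ is algebraically closed. Fix $i$. We use the notation of \S\ref{numlat} for $V=H^i_\et(X_{\bar K},\QQ_p)$ and for the image $T$ of $H^i_\et(X_{\bar K},\ZZ_p)$.

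Let $\pi$ be a uniformizer, with $\pi=p$ if $e=1$. Let $E(z)$ be its minimal polynomial over $W$ and put $\eta=E'(\pi)$. Thus $v_K(\eta)=d_K$, and $\eta$ is a unit only if $e=1$. Let $(A,I)=(W[[z]],(E))$ be the Breuil--Kisin prism, with $\varphi(z)=z^p$, and let $A^\bullet$ be its \v Cech nerve in the absolute prismatic site of $O$. Each $A^l$ is complete and completely flat over the noetherian ring $A$, hence flat.

By a \emph{crystal} we mean an $A$-module $M$ with an isomorphism $p_1^*M\simeq p_0^*M$ over $A^1$ which satisfies the cocycle condition over $A^2$. Tensor products are not completed here. By flatness, crystals form an abelian tensor category, and $\varphi^*$ is an exact functor on it. Denote by $H^0(M)$ the $W$-module of $x\in M$ such that $p_1^*x$ corresponds to $p_0^*x$. The ideals $I_k=(\varphi^k(E))$, $k\geq0$, are invertible crystals. If $J$ is a product of such ideals, put $M[J]=\ker(M\to J^{-1}\otimes M)$.

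The ring $A^1/I$ is the completed divided power algebra over $O$ on $\tau=(z_1-z_0)/E(z_0)$. Map it to $O[\varepsilon]/(\varepsilon^2)$ by $\tau\mapsto\varepsilon$, killing the higher divided powers. If $M$ is killed by $I$, its descent datum becomes $1+\varepsilon\Theta$, where $\Theta$ is the \emph{Sen operator} \cite[\S2]{AHLB}. It is $O$-linear and functorial, satisfies the Leibniz rule, and kills $H^0(M)$. It equals $\eta$ on $I/I^2$. For $k\geq1$ it vanishes on $I_k/II_k$, which embeds in $A/I$. If $M$ is $p$-power torsion, then $\Theta^p-\eta^{p-1}\Theta$ is locally nilpotent on $M$.

Let $\sR$ be the derived prismatic cohomology over $(A,I)$ of the $p$-adic completion $\widehat X$ of $X$. It has a Frobenius, and its formation commutes with completed base change of prisms. Hence $H^j(\sR\otimes^L_AM)$ is a crystal for every $(p,E)$-power torsion crystal $M$. By the Hodge--Tate comparison \cite[\S7.2]{BS}, the complex $\bar\sR=\sR\otimes^L_AO$ is the $p$-completed colimit of its conjugate filtration $\Fil_r$, $r\geq0$, and
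\[
\gr_r\bar\sR=R\Gamma(X,L\Lambda^rL_{X/O})[-r]\otimes_AI^{-r}.
\]
This is compatible with base change, so $\Theta$ acts on $\gr_r$ by $-r\eta$. Put $\sQ_r=\bar\sR/\Fil_r$. Regularity is used through the following statement, proved in \S\ref{numprop}.

\begin{prop}\mbox{}
\begin{enumerate}
\item The complex $\sQ_n$ is bounded and is killed by a power of $\pi$. The same holds with $\widehat X$ replaced by any open subset.
\item For $r>n$, the kernel of $\Theta+r\eta$ on $H^j(\sQ_n)$ has length at most $h_r^j$.
\end{enumerate}
\end{prop}

\subsection{The $\mu$-invariant}\label{nummu}
Let $S$ be the completion of $O[\Theta]$ at the ideal $(\pi,\Theta^p-\eta^{p-1}\Theta)$, and put $S_j=O[[\Theta+j\eta]]$ for $j\in\ZZ$. If $e>1$, then $S=S_j$ for all $j$. If $e=1$, then $S_j$ depends only on $j$ modulo $p$, and $S=S_0\times\dots\times S_{p-1}$.

A $p$-power torsion crystal $Y$ killed by $I$ is an $S$-module, with Matlis dual $Y^\vee=\Hom_O(Y,K/O)$. Call $Y$ \emph{admissible} if $Y^\vee$ is a finitely generated torsion $S$-module, and if there are integers $q_1,\dots,q_\lambda$ such that its characteristic ideal in each $S_j$ has a generator of the form
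\[
\pi^{\mu_j}(\Theta+q_1\eta)\cdots(\Theta+q_\lambda\eta).
\]
Put then $\lambda(Y)=\lambda=\dim_KY^\vee[1/p]$ and $\mu(Y)=(\mu_0+\dots+\mu_{p-1})/p$. Admissibility is preserved by subquotients, extensions and twists by powers of $I$. The invariants $\lambda$ and $\mu$ are additive and unchanged by twists.

For $j\notin\{q_1,\dots,q_\lambda\}$, the structure theory of $S_j$-modules gives
\begin{equation}\label{eqherb}
\len\ker(\Theta+j\eta\mid Y)-\len\operatorname{coker}(\Theta+j\eta\mid Y)=\mu_j+\sum_lv_K\bigl((q_l-j)\eta\bigr),
\end{equation}
both lengths being finite. Suppose that the $S$-module $Y$ has no nonzero quotient of finite length. Then the cokernel vanishes. The mean value of $v_K(j)$ is $e/(p-1)$, so for $j_0$ large enough
\begin{equation}\label{eqsum}
\lim_{a\to\infty}\frac1a\sum_{j=j_0}^a\len\ker(\Theta+j\eta\mid Y)=\mu(Y)+\lambda(Y)\Bigl(d_K+\frac e{p-1}\Bigr).
\end{equation}

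By the proposition, $H^{i+1}(\sQ_n)=H^i(\sQ_n\otimes^LK/O)$ has a socle of finite length and is killed by a power of $\pi$. It is therefore admissible with $\lambda=0$. Moreover \eqref{eqherb} gives $\mu_r\leq h_r^{i+1}$ for all $r>n$. Put $\mu_X=\mu(H^{i+1}(\sQ_n))$. Theorem \ref{thmmain} will follow from
\begin{equation}\label{eqgoal}
\Art(V)\leq\mu_X.
\end{equation}

Let $\cE=H^2_{(p,E)}(A)$ be the local cohomology crystal. It is $E$-divisible. Local cohomology depends only on the radical of the ideal. So $\varphi^*\cE=\cE$, and $\cE[J]=(J^{-1}/A)\otimes\QQ_p/\ZZ_p$ for each product $J$ of ideals $I_k$, compatibly with inclusions. Put
\[
\cD=H^i(\sR\otimes^L_A\cE).
\]

\begin{lem}
The crystal $\cD[I]$ is admissible, with $\lambda\leq b$ and $\mu\leq\mu_X$.
\end{lem}

\begin{proof}
The exact sequence $0\to\cE[I]\to\cE\to I^{-1}\otimes\cE\to0$ shows that $I\otimes\cD[I]$ is a quotient of the middle term of the exact sequence
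\[
H^i(\Fil_n\bar\sR\otimes^LK/O)\longrightarrow H^i(\bar\sR\otimes^LK/O)\longrightarrow H^{i+1}(\sQ_n).
\]
The first term is an iterated extension of subquotients of the modules $H^i(\gr_q\bar\sR\otimes^LK/O)$, $0\leq q\leq n$. On such a module $\Theta=-q\eta$, and its dual is finitely generated over $O$, of rank $\dim H^{i-q}(X_K,\Omega^q)$. These ranks add up to $b$.
\end{proof}

\subsection{Periods}\label{numper}
Consider the faithfully flat map $A\to\Ainf$, $z\mapsto[\pi^\flat]$, and take for $\xi$ the image of $E$. Let $\sP$ be the pro-\'etale cohomology of $X_C$ with coefficients in the period sheaf $\mathbb A_{\rm inf}$. Evaluating on the perfect prisms attached to affinoid perfectoid objects gives a morphism
\[
\sR\hotimes_A\Ainf\longrightarrow\sP,
\]
compatible with $\varphi$ and $G_K$. By the primitive comparison theorem \cite[th.~5.7]{BMS}, the cone of
\begin{equation}\label{eqprim}
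R\Gamma_\et(X_C,\ZZ_p)\otimes\Ainf\longrightarrow\sP
\end{equation}
has almost zero cohomology, that is, cohomology killed by $[x]$ for all $x$ in the maximal ideal of $O_C^\flat$.

Put $M_a=H^i(\sR\otimes^LA/I^a)[1/p]$. By the proposition, $\bar\sR$ differs from the perfect complex $\Fil_n\bar\sR$ by a complex killed by a power of $p$. Therefore completed and ordinary flat base changes of $\sR\otimes^LA/I^a$ agree after inverting $p$, and $M_a$ is a crystal. The eigenvalues of $\Theta$ on $M_1$ lie in $\ZZ\eta$.

\begin{lem}
The period maps $M_a\otimes_A\Ainf\to V\otimes\BdR/\xi^a$ are isomorphisms. They identify $\varprojlim H^0(M_a)$ with $D$.
\end{lem}

\begin{proof}
For the first assertion it is enough to show that $\sR\hotimes\Ainf\to\sP$ becomes an isomorphism after reducing modulo $\xi$ and inverting $p$. This can be checked on an affine open subset of $\widehat X$. Let $U$ be its rigid generic fibre over $C$. The $q$-th cohomology modules of both sides are twists of $\Omega^q(U)$: on the left by the proposition, and on the right by \cite[prop.~3.23]{Sch}. These descriptions are functorial.

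Each $C$-point of $U$ has a neighbourhood isomorphic to a closed ball, and the inclusion of this ball extends to a morphism from a formal affine space to $\widehat X_{O_C}$. For the formal affine space, which is smooth, the comparison map is an isomorphism after inverting $p$ (\cite[th.~17.2]{BS} and \cite[th.~8.3]{BMS}). So our map of finite projective $\cO(U)$-modules is an isomorphism near every $C$-point, hence an isomorphism.

By faithful flatness, $M=\varprojlim M_a$ is then free of rank $b$ over the $E$-adic completion of $A[1/p]$, and $M_a=M/E^aM$. Thus $M$ is a $\mathbb B^+_{\rm dR}$-crystal, with associated representation $V\otimes\BdR$. By \cite[th.~1.9 and 1.10]{GMW}, the global sections of such a crystal are the $G_K$-invariants of the associated representation.
\end{proof}

Fix an integer $m\geq1$, and put
\[
\Delta=I_0I_1\cdots I_m,\qquad\cW_0=M[1/E]/M=\varinjlim I^{-a}\otimes M_a,\qquad\cW=\bigoplus_{k=0}^m\varphi^{k*}\cW_0.
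\]
The crystal $\cW$ is $E$-divisible, since $\cW_0$ is so and $E$ is invertible on the other summands. It is the union of the subcrystals $\cW[\Delta^c]$, which have finite dimension over $K_0$.

The maps $(I^{-a}/A)[1/p]\to\cE$ induce $\cW_0\to\cD$. Pulling back by $\varphi^k$ and composing with the Frobenius $\varphi^{k*}\cD\to\cD$, one gets a morphism of crystals
\[
\alpha:\cW\longrightarrow\cD.
\]
Put $\cE_{\rm inf}=\cE\otimes_A\Ainf$. The period maps and the Frobenius of $\Ainf$ give in the same way an $A$-linear map
\[
\beta:\cW\longrightarrow\varinjlim_c V\otimes(\Delta^{-c}\Ainf/\Ainf)\longrightarrow T\otimes\cE_{\rm inf}.
\]

\begin{lem}
One has $\ker\alpha\subset\ker\beta$.
\end{lem}

\begin{proof}
Let $w\in\ker\alpha$. Its period defines a class in $H^i(R\Gamma_\et(X_C,\ZZ_p)\otimes^L\cE_{\rm inf})$. The image of this class in $H^i(\sP\otimes^L_A\cE)$ is the image of $\alpha(w)$, hence is zero. Now $\cE$ is a union of iterated extensions of $A/(p,E)$, so the cone of \eqref{eqprim} still has almost zero cohomology after tensoring with $\cE$. Thus the class is almost zero. Since $T[-i]$ is a direct summand of $R\Gamma_\et(X_C,\ZZ_p)$, the element $\beta(w)$ is almost zero too. But a nonzero submodule of $\cE_{\rm inf}$ meets its $(p,\xi)$-torsion $O_C/p$, and $O_C/p$ has no nonzero almost zero element.
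\end{proof}

\subsection{Removing the quotients of finite length}\label{numG}
In order to apply \eqref{eqsum} we modify the image $\cD'=\alpha(\cW)$. Put $Z=\alpha(\cW[\Delta^c])$ and $\cG=\cD'/Z$.

\begin{lem}
For $c$ large enough, $\cG[I]$ is admissible with $\lambda\leq b$ and $\mu\leq\mu_X$, and it has no nonzero quotient of finite length.
\end{lem}

\begin{proof}
As $\cD'$ is $E$-divisible, there is an exact sequence
\[
0\longrightarrow Z[I]\longrightarrow\cD'[I]\longrightarrow\cG[I]\longrightarrow I^{-1}\otimes Z/IZ\longrightarrow0.
\]
By \S\ref{nummu}, the first two terms are admissible, and $\cD'[I]$ has $\lambda\leq b$ and $\mu\leq\mu_X$. The $W$-module $Z$ is a torsion quotient of a finite-dimensional $K_0$-vector space, so it is divisible and cofinitely generated. Hence $Z[I]$ and $Z/IZ$, the kernel and cokernel of $E$ on $Z$, have the same finite corank. Moreover $Z/IZ$ is a quotient of $I^{-c}\otimes M_1$, so it is admissible. Thus the two extreme terms have $\mu=0$ and the same $\lambda$. This proves the first assertion.

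The dual of $\cD'[I]$ is noetherian, so $\cD'[I]$ has a largest quotient of finite length. Each element of $\cD'$ lies in $Z$ for $c$ large. We may therefore choose $c$ so that $Z[I]$ maps onto that quotient. Then $\cD'[I]/Z[I]$ has no nonzero quotient of finite length. Neither has the $p$-divisible module $Z/IZ$, and this property is stable under extensions.
\end{proof}

\subsection{Proof of theorem \protect\ref{thmmain}}
Fix $c$ as in the last lemma. Put $s=c+a_0$ and, for $a\geq s$,
\[
J_a=I^a(I_1\cdots I_m)^s.
\]
For $l\neq k$, the element $\varphi^l(E)$ acts invertibly on $\varphi^{k*}M$. Therefore
\[
J_a\otimes\cW=M[1/E]/E^aM\ \oplus\ \bigoplus_{k=1}^m\varphi^{k*}\bigl(M[1/E]/E^sM\bigr).
\]
By \S\ref{numper} we may regard $D$ as a subspace of $M$. For $x=(x_0,\dots,x_m)\in D^{m+1}$, let $w_a(x)\in H^0(J_a\otimes\cW)$ be the class of $(x_0,\varphi^*x_1,\dots,\varphi^{m*}x_m)$. The map $w_a$ is $W$-linear if $W$ acts on the $k$-th factor through $\varphi^{-k}$, and this twist does not affect lengths. Put
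\[
\Gamma_a=\ker\bigl(D^{m+1}\xrightarrow{\ w_a\ }J_a\otimes\cW\longrightarrow J_a\otimes\cG\bigr).
\]
These modules decrease with $a$. They span $D^{m+1}$, because $\cG$ is $p$-power torsion. We bound their rate of decay from both sides.

\medskip
\emph{Upper bound.} The kernel of $J_{a+1}\otimes\cG\to J_a\otimes\cG$ is $J_{a+1}\otimes\cG[I]$, and $\Theta=(a+1)\eta$ on $J_{a+1}/IJ_{a+1}$. So $w_{a+1}$ induces an injection
\[
\Gamma_a/\Gamma_{a+1}\hookrightarrow H^0(J_{a+1}\otimes\cG[I])\subset\ker\bigl(\Theta+(a+1)\eta\mid\cG[I]\bigr).
\]
Lengths over $W$ and over $O$ agree for $O$-modules. By \eqref{eqsum} and \S\ref{numG}, for $a_1$ large enough,
\begin{equation}\label{equp}
\limsup_{a\to\infty}\frac1a\len_W(\Gamma_{a_1}/\Gamma_a)\leq\mu_X+b\,d_K+\frac{eb}{p-1}.
\end{equation}

\medskip
\emph{Lower bound.} Let $x\in\Gamma_a$, so that $w_a(x)$ lies in $J_a\otimes(\cW[\Delta^c]+\ker\alpha)$. Put $J'=J_a\Delta^{-c}=I^{a-c}(I_1\cdots I_m)^{a_0}$. The map $J_a\otimes\cW\to J'\otimes\cW$ kills $J_a\otimes\cW[\Delta^c]$. By \S\ref{numper}, the image of $w_a(x)$ in $J'\otimes\cW$ is thus killed by $\beta$. Its period lies in $V\otimes\Ainf/J'$, and the kernel of
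\[
V\otimes\Ainf/J'\longrightarrow T\otimes J'\otimes\cE_{\rm inf}
\]
is $T\otimes\Ainf/J'$. Hence there exists $y\in T\otimes\Ainf$ such that, in $V\otimes\BdR$,
\[
y\equiv x_0\bmod\xi^{a-c},\qquad\varphi^{-k}(y)\equiv x_k\bmod\xi^{a_0}\quad(1\leq k\leq m).
\]
In particular $\Gamma_a\subset\Lambda_{a-c}\times\Lambda_{a_0}^m$, and $\Gamma_a$ is a lattice.

Suppose moreover that $x_0=0$. Then $y$ is divisible by $\xi^{a-c}$, because $\Ainf/\xi^{a-c}$ has no $p$-torsion. One has $\varphi^{-k}(\xi)^{p^k}\equiv\xi$ modulo $p$. With $n_k=\lfloor(a-c)/p^k\rfloor$ and $a$ large, this gives
\[
\varphi^{-k}(\xi)^{a-c}\in(p,\xi)^{n_k}\subset(p^{n_k-a_0},\xi^{a_0}),
\]
so that $x_k\in p^{n_k-a_0}\Lambda_{a_0}$.

The colength of $\Gamma_a$ in $\Lambda_{a_0}^{m+1}$ is the sum of the colengths of the image and of the kernel of $x\mapsto x_0$. Since $\Lambda_{a_0}$ has rank $eb$ over $W$, we get
\[
\len_W(\Lambda_{a_0}^{m+1}/\Gamma_a)\geq\len_W(\Lambda_{a_0}/\Lambda_{a-c})+eb\sum_{k=1}^m(n_k-a_0).
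\]
Divide by $a$, apply theorem \ref{thmlat}, and compare with \eqref{equp}:
\[
\Art(V)+b\,d_K+eb\sum_{k=1}^m\frac1{p^k}\ \leq\ \mu_X+b\,d_K+\frac{eb}{p-1}.
\]
Letting $m$ tend to infinity gives \eqref{eqgoal}.\qed

\subsection{Proof of the proposition}\label{numprop}
Call \emph{chart} an open subset $\Spf R$ of $\widehat X$ with a presentation $R=(O\otimes_WP)/(f)$, where $P$ is $p$-completely \'etale over $W\langle x_0,\dots,x_n\rangle$ and $\varphi(x_j)=x_j^p$. As $X$ is regular, the tangent spaces of its special fibre have dimension at most $n+1$. So each closed point of $X$ lies in a chart whose coordinates vanish at it.

Given a chart, lift $f$ to $F\in A\hotimes_WP$. Let $B$ be the reduction modulo $I$ of the prismatic envelope $(A\hotimes P)\{F/E\}$, and let $y\in B$ be the class of $F/E$. The $R$-algebra $B$ is $p$-complete and has no $p$-torsion. The graded pieces $\gr_lB$ of its conjugate filtration are free of rank one over $R$, and the class of $y^l$ is $l!$ times a generator \cite[\S7.2]{BS}. Since $P$ is defined over $W$, the two completed base changes of the envelope to $A^1$ are canonically identified. Hence $\Theta$ acts on $B$, as an $R$-linear derivation. Substituting $z+\varepsilon E$ for $z$ in $F/E$ gives
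\[
\Theta(y)=u,\qquad\text{where}\quad u=\partial_zF-\eta y.
\]

\begin{lem}\mbox{}
\begin{enumerate}
\item The derivation $\partial_y$ acts on $B$, and it induces a bijection $B/\Fil_l\to B/\Fil_{l-1}$ for each $l\geq0$.
\item If $u$ is a unit, then $\Theta+l\eta$ induces a bijection $B/\Fil_l\to B/\Fil_{l-1}$ for each $l\geq0$.
\item Near a closed point where $X$ is not smooth, one can choose the chart and $F$ so that $u$ is a unit.
\end{enumerate}
\end{lem}

\begin{proof}
The first two statements can be checked after the $p$-completely faithfully flat base change from $R$ to $R'=B$. Put $\zeta=y\otimes1-1\otimes y\in B\hotimes_RR'$. The $\delta$-structure lifts $y$ to a Witt vector of $B$ whose ghost components of index $k\geq1$ are the classes of $\varphi^k(F)/\varphi^k(E)$, and these lie in $R[1/p]$. So $\zeta$ lifts to a Witt vector killed by the Frobenius, which means that $\zeta$ has divided powers \cite[\S3.4]{BL}. Comparing graded pieces, one sees that $B\hotimes_RR'$ is the completed divided power algebra on $\zeta$ over $R'$, filtered by the degree. This gives (1).

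Write $u=u_0-\eta\zeta$ with $u_0=1\otimes u\in R'$. Then
\[
(\Theta+l\eta)\,\zeta^{[j]}=u_0\,\zeta^{[j-1]}+(l-j)\eta\,\zeta^{[j]}.
\]
Suppose that $u$, hence $u_0$, is a unit, and compose with the inverse of the bijection $u_0\partial_y$. One gets an endomorphism $1+\nu$ of the completed span of the $\zeta^{[j]}$, $j>l$, with $\nu(\zeta^{[j]})=(l-j)\eta u_0^{-1}\zeta^{[j+1]}$. As $\nu^p$ is divisible by $p$, the map $1+\nu$ is bijective. This gives (2).

For (3), take coordinates vanishing at the given point, and view $F$ in $W[[z,x]]$. All the $\partial f/\partial x_j$ vanish at the point. Since $X$ is regular, $F(\pi,0)$ is a uniformizer of $O$. If $e>1$, this forces $\partial_zF$ to be a unit near the point; as $\pi$ divides $\eta$, the element $u$ is a unit there. If $e=1$, take $F=f\in P$, so that $u=-y$. The relation $F=Ey$ gives $\delta(F)\equiv\delta(E)y^p$ modulo $(p,E)$. Evaluation at $x=0$ commutes with $\delta$, and $F(0)$ is $p$ times a unit. So $\delta(F)$, and therefore $y$, is a unit near the point.
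\end{proof}

Cover $\widehat X$ by finitely many charts, on each of which either $X$ is smooth or $u$ is a unit. Let $\cC^\bullet$ be the associated \v Cech--Alexander complex modulo $I$. Its terms are the reductions of the prismatic envelopes of the intersections of the charts, in the products of the corresponding $\Spf(A\hotimes P)$. It is a filtered complex of sheaves on $\widehat X$. As $X$ is a flat local complete intersection, it computes Hodge--Tate cohomology with its conjugate filtration (\cite[\S\S4.3, 7.2]{BS}, \cite[\S4.3]{BL}). The operator $\Theta$ acts on each term, and equals $-r\eta$ on $\gr_r$. Consequently $\Theta+r\eta$ induces a morphism of complexes, commuting with $\Theta$,
\[
\psi_r:\cC^\bullet/\Fil_r\longrightarrow\cC^\bullet/\Fil_{r-1}.
\]

Over one chart, the projection of $\cC^\bullet$ to the complex formed with this chart alone is a filtered quasi-isomorphism. The degree $l$ term of the latter is the completed divided power algebra over $B$ on the elements
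\[
\tau_{j,k}=(x_j^{(k)}-x_j^{(k-1)})/E\qquad(0\leq j\leq n,\ 1\leq k\leq l),
\]
and $\Theta\tau_{j,k}=-\eta\tau_{j,k}$. Modulo $I$ one has $F(x+E\tau)/E=y+\sum_j(\partial f/\partial x_j)\tau_j$. So this is the cochain complex given by the bar resolution, for a polynomial ring in $n+1$ variables acting on $B$ through the operators $(\partial f/\partial x_j)\partial_y$. Passing from the bar resolution to the Koszul resolution, one gets a filtered quasi-isomorphism onto
\begin{equation}\label{eqkos}
\bigl(B\otimes_P\Omega_{P/W}^\bullet,\ \partial_y\otimes df\wedge\bigr),\qquad\Fil_r=\bigoplus_{q=0}^{n+1}\Fil_{r-q}B\otimes\Omega^q_{P/W}.
\end{equation}
It is compatible with $\Theta$, which acts in degree $q$ of \eqref{eqkos} as $(\Theta-q\eta)\otimes1$.

Let $r\geq n$. By part (1) of the lemma, the maps $\partial_y^{\,n+1-q}$ identify the quotient of \eqref{eqkos} by $\Fil_r$ with
\[
\bigl((B/\Fil_{r-n-1})\otimes_P\Omega_{P/W}^\bullet,\ df\wedge\bigr).
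\]
The cohomology of this Koszul complex is killed by the $\partial f/\partial x_j$. The ideal they generate in $R$ contains a power of $\pi$, as $X_K$ is smooth. This proves part (1) of the proposition. It also shows that $\cC^\bullet/\Fil_r$ is acyclic where $X$ is smooth.

Let now $r>n$. On a chart where $u$ is a unit, $\psi_r$ is given in degree $q$ by $\Theta+(r-q)\eta:B/\Fil_{r-q}\to B/\Fil_{r-q-1}$. This is bijective by part (2) of the lemma. So $\psi_r$ is a quasi-isomorphism everywhere. It follows first that $H^j(\sQ_{r-1})\simeq H^j(\sQ_n)$ as $O[\Theta]$-modules. It follows also that the kernel of $\Theta+r\eta$ on $H^j(\sQ_{r-1})$ is the kernel of $H^j(\sQ_{r-1})\to H^j(\sQ_r)$. This kernel is a quotient of $H^j(\gr_r\bar\sR)\simeq H^j(X,\cK_r)$.\qed

\section{Proof of theorem \protect\ref{thmlat}}\label{seclat}

Completed unramified base change preserves $\Art(V)$ and $d_K$, and can only enlarge the lattices $\Lambda_a$. So we may assume that $\kappa$ is algebraically closed. Replacing $V$ and $T$ by the induced representations of $G_{K_0}$ changes neither $D$ nor $\Lambda_a$, and the conductor becomes $\Art(V)+b\,d_K$ \cite[VI, \S2]{Se}. So we also assume that $K=K_0$.

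Let $L/K_0$ be a finite Galois extension over which $V$ is semistable. Denote by $G$ its group, by $\nu$ its degree, by $\varpi$ a uniformizer, and by $F\in W[w]$ the minimal polynomial of $\varpi$. Let $\log$ be the branch of the logarithm with $\log p=0$. The $K_0$-space $\Dst=(V\otimes B_{\rm st})^{G_L}$ has commuting actions of $G$ and $N$, and $D=(\Dst\otimes_{K_0}L)^G$. Define an increasing filtration of $D$ by
\[
D^\rho=(\ker N)^G\quad(0<\rho\leq1),\qquad D^\rho=D\cap\bigl(\Dst\otimes L^{G^{\rho-1}}\bigr)\quad(\rho>1),
\]
where $G^\bullet$ is the upper ramification filtration. By the normal basis theorem, $\dim D^\rho=\dim\Dst^{G^{\rho-1}}$ for $\rho>1$. Therefore
\begin{equation}\label{eqart}
\Art(V)=\int_0^\infty\codim D^\rho\,d\rho.
\end{equation}

Normalize the valuation by $v(p)=1$, and extend it to finite-dimensional spaces by choosing bases. We write $\gtrsim$ for an inequality which holds up to an additive constant independent of $a$, of $x\in\Lambda_a$, and of the point $w$ considered.

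\begin{prop}
For all $\rho>0$ outside a finite set, and all $\varepsilon>0$, the class of $x\in\Lambda_a$ in $D/D^\rho$ has valuation $\gtrsim(\rho-\varepsilon)a$.
\end{prop}

This implies the theorem. Indeed, choose a basis of $\Lambda_{a_0}$ adapted to the filtration, and let $c_1,\dots,c_b\geq0$ be the corresponding jumps. The $j$-th coordinate vanishes on $D^\rho$ for $\rho<c_j$, so it has valuation $\gtrsim(c_j-\varepsilon)a$ on $\Lambda_a$ for each $\varepsilon>0$. By \eqref{eqart}, the sum of the $c_j$ is $\Art(V)$.

\subsection{Approximate solutions on an annulus}
Consider the operator $\nabla=w\,d/dw+N$ on $\Dst$-valued functions of $w$.

\begin{lem}
Let $\varepsilon>0$. For $a$ large and $x\in\Lambda_a$, there is a $\Dst$-valued analytic function $u$, defined over $K_0$, on the annulus $2/3\leq\nu\,v(w)\leq3/2$, such that
\[
u(\varpi)=\exp(-N\log\varpi)\,x,
\]
and such that, for each fixed $\rho>0$, one has $v(\nabla u(w))\gtrsim(\rho-\varepsilon)a$ at the points where $v(F(w))\geq\rho$.
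\end{lem}

\begin{proof}
Map $W[[w]]$ to $\Ainf$ by $w\mapsto[\varpi^\flat]$, so that $F$ generates $\xi\Ainf$. Choose an integer $l\geq2\nu$ with $(\nu+2)/l\leq\varepsilon$, and put
\[
\cA=W[[w]]\langle w^l/p,\,p^l/w\rangle[1/p],\qquad\cB=\Ainf\langle w^l/p,\,p^l/w\rangle[1/p].
\]
Thus $\cA$ is the ring of analytic functions on the annulus $1/l\leq v(w)\leq l$. The $W[[w]]$-module $\Ainf$ is topologically free on any lift of a $\kappa$-basis of $\Ainf/(p,w)$. So there is a $W[[w]]$-linear retraction $\Ainf\to W[[w]]$. It extends to a bounded $\cA$-linear retraction $\cB\to\cA$.

Put $\ell=\log\varpi+\log(w/\varpi)\in L[[w-\varpi]]\subset\BdR$. Then $B_{\rm st}=B_{\rm cris}[\ell]$, and we normalize $N$ as $-d/d\ell$. An element of $V\subset\Dst\otimes B_{\rm st}$ is killed by $N\otimes1+1\otimes N$, so it is obtained from its constant term in $\ell$ by applying $\exp(\ell N)$. The periods of a semistable representation lie in $\widetilde B^+_{\rm rig}[\ell,1/t]$, where $\widetilde B^+_{\rm rig}=\bigcap_k\varphi^k(B^+_{\rm cris})\subset\cB$ and $t$ is Fontaine's element \cite[\S3]{Be}. Hence, for some $h\geq0$,
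\[
\exp(-\ell N)\,V\subset\Dst\otimes t^{-h}\cB.
\]

The ring $\cB$ is a principal ideal domain. The zeros of $t$ are simple and are those of the $\varphi^k(\xi)$, $k\in\ZZ$ (see \cite{FF}). At the zero of $\varphi^k(\xi)$, the value of $w$ is algebraic over $K_0$ and has valuation $p^{-k}/\nu$. Only finitely many of these zeros lie in our annulus. So $t^h$ divides in $\cB$ a polynomial $P=F^hP_1\in W[w]$, where $P_1$ has no root with $1/p<\nu\,v(w)<p$.

It follows that $P\exp(-\ell N)$ maps $T\otimes\Ainf$ into a bounded subset of $\Dst\otimes\cB$, and maps $V\otimes\xi^a\BdR$ into $\Dst\otimes\xi^a\BdR$. For $x\in\Lambda_a$ we thus find $y$ in that bounded subset with
\begin{equation}\label{eqcong}
y\equiv P\exp(-\ell N)\,x\pmod{F^a}.
\end{equation}
The right-hand side has coefficients in $L[[w-\varpi]]/F^a=\cA/F^a$. Applying the retraction, we may assume that $y$ lies in a fixed bounded subset of $\Dst\otimes\cA$.

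Put $u=y/P$. For $a>h$, the congruence \eqref{eqcong} shows that $F^h$ divides $y$. So $u$ is analytic for $2/3\leq\nu\,v(w)\leq3/2$, and it has the required value at $\varpi$. The function
\[
g=P^2\,\nabla u=P\,\nabla y-wP'y
\]
stays in a bounded subset of $\Dst\otimes\cA$. Since $\nabla$ kills $\exp(-\ell N)x$, the congruence also gives $g=F^{a-1}g_1$ with $g_1\in\Dst\otimes\cA$.

Let $v_s$ be the Gauss valuation on the circle $v(w)=s$. One has $v_s(F)=\min(\nu s,1)$, whence $v_{1/l}(g_1)\gtrsim-a\nu/l$ and $v_l(g_1)\gtrsim-a$. The function $s\mapsto v_s(g_1)$ is concave. So for $1/l\leq s\leq2$,
\[
v_s(g_1)\gtrsim-a(\nu+2)/l\geq-\varepsilon a.
\]
As $\nabla u=F^{a-1-2h}g_1/P_1^2$, the lemma follows.
\end{proof}

\subsection{Proof of the proposition}
Call a quantity \emph{small} if its valuation is $\gtrsim(\rho-\varepsilon)a$. If a vector of $D$ is at small distance from a fixed subspace $H$ of $\Dst\otimes L$, then it is at small distance from $D\cap H$, because $D/(D\cap H)$ embeds in $(\Dst\otimes L)/H$.

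\medskip
\emph{The case $\rho<1$.} The space $D^\rho$ is constant in this range, so we may assume $\rho>2/3$. On the annulus $\rho\leq\nu\,v(w)\leq3/2$ one has $v(F(w))\geq\rho$, so $\nabla u$ is small there. Write $u=\sum_{j\in\ZZ}u_jw^j$ with $u_j\in\Dst$. The circle $v(w)=1/\nu$ is interior to this annulus, so for some fixed $\gamma>0$, uniformly in $j$,
\[
v\bigl((j+N)u_j\,\varpi^j\bigr)\gtrsim(\rho-\varepsilon)a+\gamma|j|.
\]
For $j\neq0$, inverting $j+N$ lowers valuations by at most $b\,v(j)$ plus a constant. This is absorbed by $\gamma|j|$. Hence $u(\varpi)-u_0$ and $Nu_0$ are small. It follows that $x=\exp(N\log\varpi)u(\varpi)$ is at small distance from $\ker N\subset\Dst\otimes1$. The intersection of this subspace with $D$ is $D^\rho$.

\medskip
\emph{The case $\rho>1$.} Define $s>1/\nu$ by
\[
\sum_{\sigma\in G}\min\bigl(v(\sigma\varpi-\varpi),s\bigr)=\rho.
\]
On the disc $v(w-\varpi)\geq s$ one has $v(w)=1/\nu$ and $v(F(w))\geq\rho$. By \cite[IV, \S3, lemme~3]{Se}, the conjugate $\sigma\varpi$ lies in this disc if and only if $\sigma\in G^{\rho-1}$. Excluding finitely many $\rho$, we may assume that these conjugates lie in a strictly smaller concentric disc.

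The function $\log w$ is analytic on the disc. Put $U=\exp(N\log w)\,u$. Then $wU'=\exp(N\log w)\nabla u$ is small on the disc. Integrating term by term loses only a constant on the smaller disc, so $U(\sigma\varpi)-U(\varpi)$ is small for $\sigma\in G^{\rho-1}$. As $u$ is defined over $K_0$, one has $U(\sigma\varpi)=(1\otimes\sigma)x$. Averaging over $G^{\rho-1}$, we see that $x$ is at small distance from $\Dst\otimes L^{G^{\rho-1}}$, hence from $D^\rho$.\qed

\section{Some remarks}

\subsection{Cases of equality}\label{numex}
Let $Y$ be smooth and proper over $O$, of pure relative dimension $n$, with torsion-free Hodge cohomology and Betti numbers $b_i$. Let $L/K$ be a finite extension, with different $\mathfrak d$ and with discriminant of valuation $d$. The scheme $X=Y\otimes_OO_L$ is regular; consider it over $O$. For $l\geq1$ one has $L\Lambda^lL_{O_L/O}\simeq(O_L/\mathfrak d)[l-1]$. So for $r>n$,
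\[
\cK_r\simeq\bigoplus_{q=0}^n\Omega^q_{Y/O}\otimes_O(O_L/\mathfrak d)[-q-1],
\]
and $h_r^{i+1}=b_i\,d$. The representation $H^i_\et(X_{\bar K},\QQ_p)$ is induced from a crystalline representation of $G_L$ of dimension $b_i$, so its conductor is also $b_i\,d$. Theorem \ref{thmmain} is thus an equality in all degrees.

On the other hand, let $X$ be the blow-up of a smooth proper curve over $O$ at a rational point of its special fibre. Then $H^1$ is crystalline, while $h_r^2=1$. The difference comes from the new class in the cohomology of the special fibre.

\subsection{Some questions}\mbox{}\par
(1) In the complex case, the coherent cohomology accounts for all the vanishing cycles, including those coming from the special fibre. Can one replace the conductor in theorem \ref{thmmain} by the total dimension (dimension plus Swan conductor) of the $i$-th cohomology group of the vanishing cycles?

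(2) When $e=1$, does the inequality hold for each $r>n$ separately? It does if the $h_r^{i+1}$ do not depend on $r$, for instance when $X$ is smooth outside finitely many points.

\end{document}
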